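\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\id}{\mathrm{id}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\nt}[1]{[\![#1]\!]}

\begin{document}

\title[Blow-up for a 3D stochastic Euler fluid equation]{Finite-time blow-up from smooth data for a 3D stochastic Euler fluid equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth solutions of the 3D incompressible Euler equation with Lie transport noise can blow up in finite time. For every real-analytic noise whose strain is non-degenerate at one point, there are deterministic $C^\infty$ initial data that blow up before any prescribed time, with probability as close to one as desired. No smallness or symmetry of the noise is assumed.
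\end{abstract}

\maketitle

\section{Introduction}

This paper proves that singularities form in the stochastic Euler fluid model of Holm \cite{Holm}. Crisan, Flandoli and Holm \cite{CFH} established local well-posedness and a Beale--Kato--Majda criterion for this model. Their theory leaves open whether blow-up ever occurs, or whether the noise rules it out.

\medskip\paragraph{\bf The stochastic Euler equations and regularization by noise.}
On $\T^3=\mathbb R^3/\mathbb Z^3$ the model reads
\begin{equation}\label{SE}
\dd\omega+[u,\omega]\,\dd t+\sum_l[\xi_l,\omega]\circ\dd B^l_t=0,\qquad \omega|_{t=0}=\omega_0 .
\end{equation}
Here $[u,\omega]=u\cdot\nabla\omega-\omega\cdot\nabla u$, and $u$ is the mean-zero divergence-free field with curl $\omega$. The $\xi_l$ are given divergence-free fields and the $B^l$ are independent Brownian motions.

There is evidence that such noise opposes singularities. It prevents infinite stretching of passive vector fields \cite{FMN}. For data in a prescribed ball, suitable strong transport-type noises give global solutions of viscous models with high probability \cite{FL2,Ag,ABL}; see \cite{JR} for pseudo-differential noise. The corresponding question for \eqref{SE} is raised in \cite{FL1}. Negative answers were known for simpler equations, such as Burgers' equation \cite{ABT}.

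Without noise, blow-up was proved for $C^{1,\alpha}$ data by Elgindi \cite{El}. For smooth data without boundary or force it was proved recently by OpenAI \cite{OAI} (see the exposition \cite{Zh}) and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}, following the cascade programme of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. These smooth solutions are symmetric and finely tuned, and their stability is not established. One could therefore still hope, as discussed in \cite{ABL}, that noise steers the fluid away from exceptional singular trajectories.

\medskip\paragraph{\bf Main result.} We show that it does not.

\begin{theorem}[Blow-up from smooth data]\label{intro}
Let the $\xi_l$ be real-analytic, with strain matrices that are non-degenerate at one point. For all $\bar T,\eta>0$ there is a deterministic $\omega_0\in C^\infty(\T^3;\mathbb R^3)$ for which, with probability at least $1-\eta$,
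\[
\tau_{\max}\le\bar T\qquad\text{and}\qquad\int_0^{\tau_{\max}}\|\omega(t)\|_\infty\,\dd t=\infty .
\]
\end{theorem}

The precise statement is Theorem \ref{main}. From \cite{CMZ,OAI,ABC} we take the plan of a cascade in which each generation of short waves amplifies the next. The waves are those of \cite{CC,LH,FV}. From \cite{OAI} we also take the use of Gevrey norms, the exact solutions at each stage, and the concluding stability argument. Phases are treated as independent variables, and mean and oscillatory parts are solved in triangular order, as in \cite{Ch,OAI}. The noise forces two changes.

First, the deterministic constructions use the future. They select each wave vector from the flow at a later time, and obtain the mean corrections from a two-point boundary value problem in time. Here this would make $\omega_0$ depend on the Brownian path. We instead plant a fine net of wave vectors in disjoint cells, and stop when the first wave reaches a threshold. All corrections are solved forward in time.

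Second, the noise disables the deterministic amplifier. There a shear of size $h$ amplifies an aligned wave at a rate of order $h^{1/2}$, while noise destroys the alignment in the shorter time $h^{-2/3}$. We use a \emph{pair} of almost parallel waves. The second carries $-r$ times the shear of the first, and is unwound by it as in the Orr mechanism \cite{Orr}. As the time $t_*$ of complete unwinding approaches, the pair amplifies at the rate $\sqrt{2r}/(t_*-t)$, which eventually beats the noise. Non-degeneracy of the noise is used to show that no planted wave, well or badly placed, grows comparably before then.

\medskip\paragraph{\bf Plan of the paper.}
\begin{itemize}
\item Section \ref{s2} gives the notation, the assumptions and the main theorem.
\item Section \ref{s3} proves the theorem by induction, using three technical statements: Lemma \ref{second} and Propositions \ref{amp} and \ref{corr}.
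\item Section \ref{s4} proves these statements.
\item Appendix \ref{app} derives the identities for plane waves in the presence of noise.
\end{itemize}

\section{Assumptions and main results}\label{s2}

\subsection{Setting and notation}
We write $(\nabla u)_{ij}=\partial_ju_i$ and $(b\otimes\zeta)x=(\zeta\cdot x)b$. We use the following results of \cite{CFH}. For mean-zero divergence-free $\omega_0\in H^2$, equation \eqref{SE} has a unique maximal solution, with paths in $C([0,\tau_{\max});H^2)$. On $\{\tau_{\max}<\infty\}$ its $H^2$ norm is unbounded and $\int_0^{\tau_{\max}}\|\omega\|_\infty\dd t=\infty$.

For $0<\rho\le1$ we use the Gevrey norm
\[
\|f\|_\rho=\sum_\gamma\frac{\rho^{|\gamma|}}{\gamma!\,|\gamma|!}\sup|\partial^\gamma f| .
\]
It is submultiplicative, and $\|\partial f\|_{\rho-\ell}\le C\ell^{-2}\|f\|_\rho$. When $\rho$ is reduced to $\rho'$, the terms with $\gamma\ne0$ gain a factor $\rho'/\rho$. By power series, pointwise bounds on inverses and on compositions with analytic maps therefore become Gevrey bounds after a polynomial reduction of the radius.

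Let $F(t)$ be a path of invertible matrices, $\Omega$ a vector and $m\neq0$. The \emph{amplitude equation for $(F,\Omega,m)$} is
\begin{equation}\label{A}
m\times G\dot w=(\Omega\cdot m)\,w,\qquad w\cdot m=0,\qquad G=F^TF .
\end{equation}
It describes the Lagrangian displacement of a short wave (Appendix \ref{app}). It is a linear $2\times2$ system, whose matrix is traceless and bounded by $|\Omega||F^{-1}|^2$. Its propagator is denoted by $U(t,s)$. For constant $Q$ with $\det Q=1$,
\begin{equation}\label{cov}
w\mapsto Qw\ \text{ maps solutions for }(F,\Omega,m)\text{ to solutions for }(FQ^{-1},Q\Omega,Q^{-T}m).
\end{equation}

\subsection{Assumptions on the noise and a pathwise formulation}
Let $S_l=\frac12(\nabla\xi_l+\nabla\xi_l^T)$. We assume:
\begin{itemize}
\item[(H1)] The $\xi_l$ extend holomorphically to a common strip around $\T^3$, on which $\sum_l\sup|\xi_l|^2<\infty$.
\item[(H2)] At some point $x_0$, $\ \sum_l(q\cdot S_l(x_0)p)^2>0$ for every orthonormal pair $p,q$.
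\end{itemize}
Assumption (H1) implies the hypotheses of \cite{CFH}.

\begin{remark}
Assumption (H2) says that no nonzero singular traceless symmetric matrix is orthogonal to all the $S_l(x_0)$. It holds for four generic fields. It also holds for Fourier noise that contains the sine and cosine modes, with both polarizations, of two wave vectors that are neither parallel nor orthogonal. Indeed, two such vectors cannot both be eigenvectors of $p\otimes q+q\otimes p$.
\end{remark}

Let $\phi_t$ be the volume-preserving flow of $\sum_l\xi_l\circ\dd B^l$. Cut off the extended fields inside the strip. The resulting flow on $\T^3\times\mathbb R^3$ is $\frac25$-H\"older in time with values in $C^1$ \cite{Ku}, and it is holomorphic until it meets the cutoff. So, on a fixed thinner strip, the event
\begin{equation}\label{tame}
\phi_t\text{ is holomorphic and }\sup|\phi_t-\phi_s|\le|t-s|^{1/3}\quad\text{for }s,t\le T_0
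\end{equation}
has probability tending to one as $T_0\to0$. We always work on this event, with $T_0\le 1$.

By the It\^o--Wentzell formula, $\tilde\omega=\phi_t^*\omega$ and $\tilde u=\phi_t^*u$ satisfy $\partial_t\tilde\omega+[\tilde u,\tilde\omega]=0$. The map $\tilde\omega\mapsto\tilde u$ gains one derivative. The usual energy estimates (see \cite{CFH}) thus hold pathwise:
\begin{equation}\label{en}
\begin{aligned}
\tfrac{\dd}{\dd t}\|\tilde\omega\|_{H^2}&\le C\|\tilde\omega\|_{H^{7/4}}\|\tilde\omega\|_{H^2}\quad\text{for smooth solutions},\\
\tfrac{\dd}{\dd t}\|\tilde\omega-\tilde\omega'\|_{L^2}&\le C(\|\tilde\omega\|_{H^2}+\|\tilde\omega'\|_{H^2})\|\tilde\omega-\tilde\omega'\|_{L^2}.
\end{aligned}
\end{equation}
For a map $Y(t,a)$ that is $C^1$ in time, with $Y(0)=\id$, put $p=\nabla\phi_t(Y)^T\nabla\phi_t(Y)\dot Y$ and
\[
\cE(Y)=\Big(\partial_t\det\nabla Y,\ \ \sum_i\nabla p_i\times\nabla Y^i,\ \ \int\nabla\phi_t(Y)\dot Y\,\dd a\Big).
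\]
We write $X=\phi_t\circ Y$ and $F=\nabla\phi_t(Y)\nabla Y$. The \emph{residual} of $Y$ for the initial vorticity $\Omega$ is $\cE(Y)-(0,\Omega,0)$. Its vanishing expresses incompressibility, Cauchy's formula $\omega\circ X=F\Omega$, and $\int u=0$, where $u\circ X=\nabla\phi_t(Y)\dot Y$. We then call $Y$ an \emph{exact solution}. If a smooth exact solution exists on $[0,T]$, then \eqref{en} and \cite{CFH} show that $\tau_{\max}>T$ and that $X$ is the flow of the solution of \eqref{SE}.

A triple $R=(R^1,R^2,R^3)$ is \emph{compatible} if $R^1$ and $R^2$ have mean zero and $\nabla\cdot R^2=0$. The first component of $\cE$ is a divergence and the second is a curl. Hence residuals are compatible, and so are the values of the linearization $D\cE(Y)$.

\subsection{Statement of the main result}

\begin{theorem}\label{main}
Assume {\rm(H1)} and {\rm(H2)}. Let $\bar u$ be smooth, divergence-free and of mean zero, and let $\bar T,\eta>0$ and $\nu\in(0,1)$. There is a deterministic, divergence-free, mean-zero $u_0\in C^\infty(\T^3;\mathbb R^3)$ with $\|u_0-\bar u\|_{C^\nu}\le\eta$, such that the maximal solution of \eqref{SE} with $\omega_0=\operatorname{curl}u_0$ satisfies
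\[
\mathbb P\Big(\tau_{\max}\le\bar T,\ \ \int_0^{\tau_{\max}}\|\omega(t)\|_\infty\,\dd t=\infty\Big)\ge1-\eta .
\]
\end{theorem}

\begin{remark}
The datum depends on the fields $\xi_l$, so there is no conflict with results in which the noise is chosen after the data. We do not obtain probability one, nor a description of the singularity. Noises violating (H2), including zero noise, are not covered.
\end{remark}

\section{Proof of the main result}\label{s3}

\subsection{Phases as independent variables}\label{lifts}
Fix a mean-zero $\psi:\T\to[-1,1]$ equal to $\pm1$ on closed arcs $I_\pm$, and let $\psi_1$ be its mean-zero primitive. Fix a cutoff $\tilde\chi$ supported in $I_+\cup I_-$ and equal to $1$ on smaller arcs $I'_\pm$. All have finite Gevrey norms.

Let $\mathbb X$ be a torus with a gradient $\nabla$ and a class of admissible functions. To begin with, $\mathbb X=\T^3$ and all smooth functions are admissible. Let $\cU\subset\mathbb X$ be closed, let $m_1,m_2$ be locally constant vectors on $\cU$ with lengths in $[1,2]$, and let $k$ be large. The \emph{extension} $\mathbb X\times\T^2$ has the gradient
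\[
\nabla+km_1\partial_{\theta_1}+k^2m_2\partial_{\theta_2},
\]
whose components commute. Its admissible functions are $f=f_0(z)+f_1(z,\theta_1)+f_2(z,\theta_1,\theta_2)$, where $f_0$ is admissible on $\mathbb X$, each $f_j$ with $j=1,2$ has zero $\theta_j$-mean and vanishes for $z\notin\cU$, and $f_2$ also vanishes for $\theta_1\notin I_+\cup I_-$. They form an algebra. On an extension, $\cE$, $F$ and compatibility are defined using the extended gradient and the mean over all variables.

On an extension of $\T^3$, the substitution $\iota(a)=(a,km_1\cdot a,k^2m_2\cdot a)$ turns the extended gradient into the ordinary one. We call this \emph{collapsing} the phases. It costs a factor $Ck^2$ in the radius and commutes with the first two components of $\cE$. For the third component we use
\begin{equation}\label{mean}
\Big|\int f-\int f\circ\iota\Big|\le Ce^{-N}\|f\|_\rho\qquad\text{if }k\ge C(N/\rho)^2 .
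\end{equation}
Indeed, $f_j$ is the extended divergence of $k^{-j}|m_j|^{-2}m_j\partial_{\theta_j}^{-1}f_j$, up to a function of the same type that is smaller by the factor $C\ell^{-2}/k$ after a radius loss $\ell$. Both integrals annihilate divergences, and we repeat this $N$ times with $\ell=\rho/N$.

Given nondecreasing weights $0<\mu_1(t)\le\mu_0(t)\le1$, put
\[
\nn f_\rho=\sup_t\Big(\frac{\|f_0\|_\rho}{\mu_0}+\frac{\|f_1\|_\rho+\|f_2\|_\rho}{\mu_1}\Big),\qquad\nt f_\rho=\nn f_\rho+\nn{\dot f}_\rho .
\]

\subsection{The inductive statement}
We shall fix a small $c>0$, and then large $C_0$, $C_1$, $L_1$, in this order. Constants $C$ do not depend on $n,C_0,C_1,L_1$. For $n\ge1$ set
\begin{gather*}
\lambda_n=e^{L_n},\qquad r_n=e^{\sqrt{L_n}},\qquad L_{n+1}=\sqrt{r_n}\,L_n^{2/3},\qquad K_n=\lambda_n^{C_0},\\
P_n=\exp(\sqrt{r_n}\,L_n^{3/5}),\qquad\Gamma_n=\exp(\sqrt{r_n}\,L_n/30).
\end{gather*}
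Set also $K_0=P_0=1/\Gamma_0=L_1$, and $k_n=K_n^{C_1}$ for $n\ge0$. Then $\log\Gamma_n/L_{n+1}\to\infty$. For any fixed $b$, if $L_1$ is large, then for all $n\ge0$
\begin{equation}\label{scales}
L_{n+1}\le K_n,\quad k_n^b\le r_{n+1},\quad(r_{n+1}P_n)^b\le\lambda_{n+1},\quad e^{k_n^b}\,r_{n+1}^{b\sqrt{r_{n+1}}}\lambda_{n+1}^b\le P_{n+1}.
\end{equation}
One may think of $\Gamma_n$ as the amplification available at stage $n$, and of $P_n$ as its uncertainty.

\begin{definition}\label{stage}
\emph{Stage $n$} consists of the following deterministic objects.
\begin{itemize}
\item A torus $\mathbb X_n$. It is $\T^3$ for $n=0$, and an extension of $\T^3$ with frequency $k_n$ for $n\ge1$.
\item A curl $\Omega^\sharp$ on $\mathbb X_n$. The initial vorticity of the stage is $\Omega_n=\Omega^\sharp\circ\iota$.
\item Finitely many \emph{cells} $\mathcal C_i\subset\mathbb X_n$, which are disjoint closed balls in $a$ times arcs in the phases. Functions supported in $\cU=\bigcup\mathcal C_i$ are admissible, and every point of $\cU$ is within $C/k_n$ of $\iota(\T^3)$.
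\item An orthonormal frame $f$, $e$, $m=f\times e$, constant on each cell, with $|\Omega^\sharp\cdot m|\ge1/K_n$ on $\cU$.
\item A cutoff $0\le\chi\le1$, supported at distance at least $1/K_n$ from $\mathbb X_n\setminus\cU$. Both $\chi$ and $\Omega^\sharp$ have norm at most $K_n$ at radius $1/K_n$.
\end{itemize}
It also comprises an event $\mathcal G_n$, on which there is $T_n\le T_0$ such that the following hold on $[0,T_n]$.
\begin{itemize}
\item[(a)] There is an exact solution $Y$ for $\Omega_n$ such that $\dot Y,\nabla Y,\nabla\dot Y$ have norm at most $K_n$ at radius $k_n^{-3}$, and $|Y-\id|\le(2-2^{-n})T_0^{1/2}$.
\item[(b)] There is $Y^\sharp$ on $\mathbb X_n$ such that $Y^\sharp-\id,\dot Y^\sharp,\nabla Y^\sharp,\nabla\dot Y^\sharp$ have norm at most $K_n$ at radius $1/K_n$. Its residual is at most $\exp(-k_n^c)$ at that radius. So are $Y^\sharp\circ\iota-Y$ and its time derivative at radius $k_n^{-3}$. If $k_n^{-c}\le\ell<\rho\le1/K_n$ and $R$ is compatible, there is $Z$ with $Z(0)=0$ such that, with weights $1$,
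\[
\nt Z_{\rho-\ell}\le\lambda_{n+1}\nn R_\rho,\qquad\nn{D\cE(Y^\sharp)Z-R}_{\rho-\ell}\le k_{n+1}^{-2}\nn R_\rho .
\]
\item[(c)] There are nondecreasing $g,g_i$ with $g(0)=g_i(0)=1$ such that, for $s\le t$,
\[
|U(t,s)|\le K_n\,g_i(t)/g_i(s),\qquad g_i(t)/g_i(s)\le P_n\,g(t)/g(s).
\]
Here $U$ is the propagator for $(F^\sharp,\Omega^\sharp,m)$ at any point of $\mathcal C_i$, or for $(F,\Omega_n,m)$ at any point of $\iota^{-1}\mathcal C_i$.
\item[(d)] Let $w(t,a)=\chi(\iota a)\,U(t,0)f$, for the exact solution. Let $\Psi(t)$ and $\Phi(t)$ be the maxima of $|w|$ and $|e\cdot w|$ over $[0,t]\times\T^3$. Then $g\le P_n\Psi$ and $\Phi(T_n)\ge\Gamma_n$.
\end{itemize}
\end{definition}

Fix a small closed ball $\mathcal B$ centred at $x_0$ such that (H2) holds uniformly on the doubled ball. All cells will lie over $\mathcal B$. For small $T_0$, (a) and \eqref{tame} keep the trajectories $X$ that start in $\mathcal B$ inside the doubled ball.

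\begin{proposition}\label{step}
Given stage $n$, there is a stage $n+1$ with $\mathcal G_{n+1}\subset\mathcal G_n$ and $\mathbb P(\mathcal G_n\setminus\mathcal G_{n+1})\le C/K_n$. Moreover $\Omega_{n+1}-\Omega_n=\operatorname{curl}V_n$, where
\[
\|V_n\|_{C^j}\le C(j)\,k_{n+1}^{2j+1}/\Gamma_n\quad(j\ge0),\qquad\|V_n\|_{C^\nu}\le\lambda_{n+1}^Ck_{n+1}^{\nu-1}.
\]
\end{proposition}

We prove this in the following subsections. First we deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{main}]
After a small change in $C^\nu$, we may assume that $\bar u$ is a trigonometric polynomial and that $\Omega_0=\operatorname{curl}\bar u$ does not vanish at $x_0$. Take $m$ parallel to $\Omega_0(x_0)$, and shrink $\mathcal B$ so that $\Omega_0\cdot m\neq0$ on it. The only cell of stage $0$ is $\mathcal B$, with a cutoff equal to $1$ at $x_0$.

Let $\mathcal G_0$ be the event \eqref{tame}, with $T_0\le\bar T$ so small that $\mathbb P(\mathcal G_0)\ge1-\eta/2$. The map $\id+t\bar u$ has residual $O(T_0^{1/3})$. For small $T_0$ and large $L_1$, Lemma \ref{base} gives (a) and (b) with $Y^\sharp=Y$. Property (c) holds with $g=g_1=1$. So does (d), because $|e\cdot\dot w(t,x_0)|$ is bounded below for a short deterministic time.

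Now iterate Proposition \ref{step}. Since $\Gamma_n$ eventually exceeds every power of $k_{n+1}$, the $\Omega_n$ converge in $C^\infty$ to some $\omega_0$. If $C_1$ and $L_1$ are large, its velocity is within $\eta$ of $\bar u$ in $C^\nu$, and $\mathcal G=\bigcap\mathcal G_n$ has probability at least $1-\eta$.

Suppose that $\tau_{\max}>T_0$ for the datum $\omega_0$ and a path in $\mathcal G$. Let $R=\sup_{[0,T_0]}\|\tilde\omega\|_{H^2}$, and let $\tilde\omega_n$ be the solution of stage $n$. While $\|\tilde\omega_n\|_{H^{7/4}}\le R+1$, the estimates \eqref{en} bound $\tilde\omega_n$ in $H^2$ uniformly in $n$, and show that $\|\tilde\omega_n-\tilde\omega\|_{L^2}\to0$. By interpolation the difference also tends to zero in $H^{7/4}$. For large $n$, the $H^2$ bound therefore persists on all of $[0,T_n]$.

It follows that $F^{-1}$, and with it the matrix of \eqref{A}, is bounded uniformly in $n$. This contradicts $\Phi(T_n)\ge\Gamma_n\to\infty$. Hence $\tau_{\max}\le T_0$ almost surely on $\mathcal G$, and the vorticity integral diverges by \cite{CFH}.
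\end{proof}

From now on stage $n$ is given, and we write
\[
K=K_n,\quad P=P_n,\quad\Omega=\Omega_n,\quad\lambda=\lambda_{n+1},\quad\eps=1/\lambda,\quad r=r_{n+1},\quad k=k_{n+1}.
\]
Both $x\lesssim y$ and $x=O(y)$ mean $|x|\le K^Cy$, and $\asymp$ denotes two-sided bounds of this kind. The symbol $\lambda^{o(1)}$ stands for $(rPk_n)^C$, which by \eqref{scales} is below any fixed positive power of $\lambda$.

\subsection{Choice of the amplitude and of the final time}
By (a) and \eqref{tame}, $F^{\pm1}$ and the matrix of \eqref{A} are $O(1)$ in $C^{1/3}_t$. We claim that
\begin{equation}\label{PsiPhi}
\Psi\le2+K^C\Phi .
\end{equation}
If $|w(s)|\ge2$, then $s\gtrsim1$, and $|w|\ge|w(s)|/2$ on a preceding interval of length $\gtrsim1$. Since $|\Omega\cdot m|\ge1/K$, equation \eqref{A} gives $|w|\lesssim|e\cdot\dot w|+|e\cdot w|$. So $e\cdot w$ cannot stay below $K^{-C}|w(s)|$ on that interval if $C$ is large. This proves \eqref{PsiPhi}.

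For $y\le\log\Gamma_n$ let $\tau(y)$ be the first time at which $\Phi=e^y$. Call $y$ \emph{bad} if $\tau(y)-\tau(y')>K(y-y')$ for some $y'<y$. The function $\tau$ is monotone and bounded by $1$. By the weak-type maximal inequality, the bad levels have measure at most $C/K$. By Fubini's theorem, there is a deterministic $y\in[\log\Gamma_n-1,\log\Gamma_n]$ that is bad with probability at most $C/K$. We discard that event and set
\[
t_*=\tau(y),\qquad T=T_{n+1}=t_*-\lambda^{-7/10},\qquad\sigma=\lambda e^{-y},\qquad\alpha=\sigma w .
\]
The number $\sigma\le3\lambda/\Gamma_n$ is deterministic. For a sign $\varsigma=\pm$, put $\delta=1-\varsigma\eps\,e\cdot\alpha$. Since $\Phi(t)\le e^ye^{-(t_*-t)/K}$, on $[0,t_*]$ we have
\begin{equation}\label{delta}
|\alpha|\lesssim\lambda,\qquad\sigma g\lesssim P\lambda,\qquad\delta(0)=1,\qquad\frac{t_*-t}{2K}\le\delta\le2,\qquad\|\dot\delta\|_{C^{1/3}_t}\lesssim1 .
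\end{equation}
For some $(a_*,\varsigma_*)$ we have $\delta(t_*)=0$. In particular $t_*\gtrsim1$.

The approach of $\delta$ to zero is transversal. There is $\delta_0=K^{-C}$ such that
\begin{equation}\label{trans}
\dot\delta\le-1/(4K)\qquad\text{whenever }\delta\le\delta_0 .
\end{equation}
To see this, choose $\ell=K^{-C}$ so small that, in time $\ell$, $\delta$ varies by less than $1/2$ and $\dot\delta$ by less than $1/(8K)$. Then compare $\delta(t)\le\delta_0\le\ell/(8K)$ with $\delta(t-\ell)\ge\ell/(2K)$.

\subsection{The pair of waves}
Let $m_1=m$ and $m_2=m+\eps e$. For each label $a$ and sign $\varsigma$, put $Q_1=I+\varsigma\alpha\otimes m_1$. Let $\beta$ solve the amplitude equation for $(FQ_1,\Omega,m_2)$, with $\beta(0)=\varsigma\alpha(0)$. Set
\[
Q_2=I-r\beta\otimes m_2,\qquad\hat F=FQ_1Q_2,\qquad Q^\circ=Q_1(0)Q_2(0).
\]
The matrix $Q^\circ$ is deterministic. The Eulerian wave vectors and velocities are
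\[
\zeta_1=F^{-T}m,\quad b_1=\varsigma F\dot\alpha,\quad\zeta_2=(FQ_1)^{-T}m_2=\delta\zeta_1+\eps F^{-T}e,\quad b_2=-rFQ_1\dot\beta .
\]
Let $n_2=\zeta_2/|\zeta_2|$, and let $\Pi$ be the projection onto $n_2^\perp$. The pair adds the velocity gradient $N=b_1\otimes\zeta_1+b_2\otimes\zeta_2$. Its \emph{shear} is $h=\Pi Nn_2$.

\begin{lemma}[The second wave]\label{second}
{\rm(i)} Suppose that $|\alpha|\lesssim\lambda$ and $\delta\gtrsim1$ on $[0,t']$, with exact or lifted coefficients. There the matrix of the equation for $\beta$ is a rational function of $F,\Omega,\eps\alpha$ with denominator $\gtrsim1$, and its propagator is $O(g_i(t)/g_i(s))$.

{\rm(ii)} With exact coefficients, the propagator on $[0,T]$ is at most $\lambda^C\min\{g_i(t)/g_i(s),e^{K^C(t-s)}\}$. Moreover, for some $\hat\delta=\delta+O(\eps)$,
\begin{equation}\label{track}
|\Pi b_1+(\hat\delta/r)b_2|\le\lambda^{1/2},\qquad|\eps\,e\cdot\dot\beta+\dot\delta/\delta^2|\le\lambda^{-1/4}\delta^{-2}.
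\end{equation}
\end{lemma}

The next proposition is the core of the paper. It bounds the growth of every planted wave, and shows that a well-placed wave almost attains the bound. Put
\[
\hat g(t)=\max\Big\{1,\frac{\lambda^{-2/3}}{t_*-t}\Big\}^{\sqrt{2r}},\qquad\hat P=P_{n+1}^{1/10}.
\]

\begin{proposition}[Amplification]\label{amp}
Fix a deterministic family of at most $\lambda^{C'}$ triples $(a,\varsigma,m')$, with $a\in\iota^{-1}\cU$ and $m'$ not parallel to $m_2$. Outside an event of probability $1/K$, the amplitude equation for $(\hat F,\Omega,m')$ has the following properties on $[0,T]$, for every triple. The constants $C$ do not depend on $C'$.

{\rm(i)} There is a nondecreasing $g'$ with $g'(0)=1$ such that, for $s\le t$,
\[
|U(t,s)|\le\lambda^Cg'(t)/g'(s),\qquad g'(t)/g'(s)\le\hat P\,\hat g(t)/\hat g(s).
\]

{\rm(ii)} Let $\mathbf n$ be the unit vector along $\hat F^{-T}m'$. Suppose that $\delta(t_*)\le\eps$, and that $|\mathbf n\cdot n_2|+|\mathbf n\cdot h|\le\eps^2$ at time $T$. Then $|\Omega\cdot m'|\ge\lambda^{-C}|m'|$. Moreover, there are $s_1<T$ with $\hat g(s_1)\le\hat P$, and a solution $w$ with $|w(s_1)|=1$, such that
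\[
|w(s)|\le\lambda^C|w(t)|,\qquad|w(t)|\ge\hat g(t)/\hat P\qquad(s_1\le s\le t\le T).
\]
\end{proposition}

\subsection{From the pair to an exact solution}\label{exact}
We take as \emph{base} either $(\T^3,Y,\Omega)$ or $(\mathbb X_n,Y^\sharp,\Omega^\sharp)$, and compute $\alpha,\beta$ from its coefficients. We extend the base by two phases with frequency $k$, over $\iota^{-1}\cU$ or $\cU$ respectively. A \emph{profile} $y=(Y_0,y_1,y_2)$ stands for the map $Y_0+y_1/k+y_2/k^2$. Differences of profiles are measured by $\nt\cdot$ applied to the three entries.

The reference profile $y^*$ has $Y_0^*$ equal to the base map, and
\[
y_1^*=\psi_1(\theta_1)\nabla Y_0^*(\alpha-\alpha(0)),\qquad
y_2^*=-r\tilde\chi(\theta_1)\psi_1(\theta_2)\nabla Y_0^*Q_1(\beta-\beta(0))\quad(\theta_1\in I_\varsigma).
\]
The new vorticity is $\Omega$ plus the extended curl of the deterministic field
\begin{equation}\label{V}
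(\alpha(0)\times\Omega)\big(k^{-1}\psi_1(\theta_1)-rk^{-2}\tilde\chi(\theta_1)\psi(\theta_1)\psi_1(\theta_2)\big).
\end{equation}
We let $V_n$ be the collapse of \eqref{V}. It satisfies the bounds of Proposition \ref{step}.

Since $m_j\times(\alpha(0)\times\Omega)=(\Omega\cdot m_j)\alpha(0)$, the new vorticity equals $\Omega^{(2)}$ up to terms with a factor $1/k$, where $\Omega^{(0)}=\Omega$ and
\[
\Omega^{(1)}=\Omega+\psi(\theta_1)(\Omega\cdot m_1)\alpha(0),\qquad
\Omega^{(2)}=\Omega^{(1)}-r\tilde\chi(\theta_1)\psi(\theta_1)\psi(\theta_2)(\Omega\cdot m_2)\alpha(0).
\]
Apply \eqref{rank} twice, using \eqref{A} and, the second time, \eqref{cov} with $Q=Q_1(0)$. It follows that every term in the residual of $y^*$ contains a factor $1/k$, or the residual of the base, or its time integral. For $(\theta_1,\theta_2)\in I'_\varsigma\times I'_+$, the leading parts of the new deformation and vorticity are
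\begin{equation}\label{plateau}
\hat F(Q^\circ)^{-1}\qquad\text{and}\qquad Q^\circ\Omega .
\end{equation}

\begin{proposition}[Correction step]\label{corr}
There is a constant $C_3$ with the following property. Let $\Lambda=k^{1/C_3}$ and $\ell\ge1/\Lambda$. Let $\rho$ be so small that the Taylor series of $\phi_t$ about $Y_0^*$ converge in $\|\cdot\|_\rho$. Assume:
\begin{itemize}
\item[(P1)] At radius $\rho$, the following have norm at most $\Lambda$: $Y_0^*-\id$, $\dot Y_0^*$, $\Omega$, $F^{\pm1}$, $\alpha$, $\beta$, and the inverse Gram matrices of $F$ on $m_1^\perp$ and of $FQ_1$ on $m_2^\perp$. The norms of $y_j^*,\dot y_j^*$ are at most $\Lambda\mu_1/\mu_0$. The residual of the base is at most $1/k$.
\item[(P2)] For $\rho'\le\rho$ and compatible $R_0$ on the base, there is $Z_0$ with $Z_0(0)=0$, $\nt{Z_0}_{\rho'-\ell}\le\Lambda\nn{R_0}_{\rho'}$ and $\nn{D\cE(Y_0^*)Z_0-R_0}_{\rho'-\ell}\le k^{-1}\nn{R_0}_{\rho'}$.
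\item[(P3)] The propagators for $\alpha$ and $\beta$ have norm at most $\Lambda\mu_1(t)/\mu_1(s)$ at radius $\rho$.
\end{itemize}
Let $10\ell<\rho'\le\rho$, and suppose that $\nt{y-y^*}_{\rho'}\le k^{-1/2}$ for the weights $(1,\mu_1/\mu_0)$. Then for every compatible $R$ there is $Z$ with $Z(0)=0$ such that, for the weights $(\mu_0,\mu_1)$,
\[
\nt Z_{\rho'-10\ell}\le k^{1/10}\nn R_{\rho'},\qquad\nn{D\cE(y)Z-R}_{\rho'-10\ell}\le\tfrac14\nn R_{\rho'} .
\]
If $R$ is the residual of $y$ and $\nn R_{\rho'}\le k^{-2/3}$, then the residual of $y-Z$ is at most $\frac12\nn R_{\rho'}$ at radius $\rho'-10\ell$.
\end{proposition}

Starting within $\frac12k^{-1/2}$ of $y^*$ with residual $\eta_0\le k^{-2/3}$, we can thus take $J$ steps. They cost $10J\ell$ in radius, reduce the residual to $2^{-J}\eta_0$, and move the profile by at most $2k^{1/10}\eta_0$.

We cannot begin with the exact base. General perturbations of it may grow by $e^{K^C}$, which is far larger than $k$. The lifted base has the much better bound (b), but it permits only a limited number of steps. We therefore use the two bases in turn.

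Choose $C_2$ so large that Lemma \ref{base}(i) holds, that $t_*>K^{-C_2}$, and that the exact propagators for $\alpha,\beta$ are at most $\lambda^Ce^{K^{C_2}(t-s)}$. Put $t_1=t_*-K^{-C_2}$.

\smallskip\textbf{Step 1} (lifted base, on $[0,t_1]$). Let $\alpha^\sharp$ be the lifted amplitude. By (b) and Gr\"onwall's lemma, $\alpha^\sharp\circ\iota-\alpha$ is at most $\exp(-k_n^c/2)$ when $C_1$ is large. By (c), \eqref{delta} and Lemma \ref{gev}(i), $\|\eps\alpha^\sharp\|_{K^{-C}}\lesssim P^2$.

Let $S=\max\{1,\sup|\eps\alpha^\sharp(t)|\}$. Since $\log P\le K$, Lemma \ref{gev}(iii) gives $\|\eps\alpha^\sharp(t)\|_{K^{-C}}\lesssim S$. Every point of $\cU$ is within $C/k_n$ of $\iota(\T^3)$. Hence $S\lesssim1+S/k_n$, and so $S\lesssim1$ for large $C_1$. In the same way, \eqref{delta} gives $\delta\gtrsim1$ on all of $[0,t_1]\times\cU$.

By Lemmas \ref{second}(i) and \ref{gev}(i), both propagators are now $O(Pg(t)/g(s))$ in norm, at a radius $\rho_1=K^{-C}$. Take
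\[
\mu_0=1,\qquad\mu_1=g/g(t_1),\qquad J=\lceil K^{C_2+2}\rceil,\qquad\ell=\rho_1/(40J).
\]
For large $C_1$ we have $\ell\ge k_n^{-c}$, so (b) gives (P2). Since $\sigma g(t_1)\le\lambda^2$, (P1) and (P3) hold as well.

After one radius loss $\ell$, the residual of $y^*$ is at most $\Lambda^C/k$, which is below $k^{-9/10}$ if $C_3$ is large. Its oscillating terms have the required weight because each contains some $y_j^*$ or $\alpha(0)$. After $J$ steps we have a profile within $2k^{-4/5}$ of $y^*$, with residual at most $2^{-J}$. We collapse the two old phases. By \eqref{mean}, the residual on $[0,t_1]$ is then at most $k^{-1}\exp(-K^{C_2})$.

\smallskip\textbf{Step 2} (exact base, on $[0,T]$). Take $\mu_0=\mu_1=\exp(K^{C_2}(t-T))$. By (a), (c) and Lemmas \ref{second}(ii) and \ref{gev}(i), properties (P1) and (P3) hold at a radius $\rho_2=\lambda^{-C}$, even with $\lambda^C$ in place of $\Lambda$. We now fix $c$ so small that Lemma \ref{base}(i) gives (P2) for all $\ell\ge k^{-3c}$.

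On $[0,t_1]$ the two reference profiles differ by less than $1/k$ at radius $\rho_2$, by (b) and Gr\"onwall's lemma in the Gevrey algebra. So the result of Step 1 differs from the present $y^*$ by at most $Ck^{-4/5}$. Extend this difference to $[t_1,T]$ affinely in time, so that it stays $C^1$.

The resulting profile has weighted residual at most $k^{-2/3}$. On $[0,t_1]$ this follows from Step 1. On $[t_1,T]$ the residual is at most $\Lambda^Ck^{-4/5}$, and the weight is at least $1/3$. We take $J=\lceil k^{2c}\rceil$ steps with $\ell=\rho_2/(40J)$. The result is the map $Y^\sharp$ of stage $n+1$, defined on $\mathbb X_{n+1}=\T^3\times\T^2$.

To obtain the linear statement in (b), apply the linear part of Proposition \ref{corr} at this profile $\lceil k^c\rceil$ times, each time to the preceding error. Removing the weights costs $\exp(K^{C_2})$. The solution is thus bounded by $Ck^{1/10}\exp(K^{C_2})\le\lambda_{n+2}$. The relative error is at most $4^{-k^c}\exp(K^{C_2})\le k_{n+2}^{-2}$.

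\smallskip\textbf{Step 3} (exact solution). Collapse the two remaining phases. The collapsed map has $\dot Y,\nabla Y,\nabla\dot Y$ bounded by $\lambda^C$ at radius $\lambda^{-C}k^{-2}$. By \eqref{mean} its residual is at most $\exp(-k^{2c}/2)$. For large $C_1$, Lemma \ref{base}(ii) corrects it to an exact solution. This proves (a) and (b) for stage $n+1$, provided that $C_0$ is large.

For $(\theta_1,\theta_2)\in I'_\varsigma\times I'_+$, the new deformation and vorticity, lifted or exact, are within $k^{-1/3}$ of \eqref{plateau}. The quantities in \eqref{plateau}, as well as $n_2$ and $h$, are $\lambda^C$-Lipschitz in $a$.

\subsection{The new cells}
Write $K'=K_{n+1}$. For a large constant $C_4$, choose at most $\lambda^{6C_4}$ deterministic triples $(a_i,\varsigma_i,m^{(i)})$ that are $\lambda^{-C_4}$-dense in $\operatorname{supp}(\chi\circ\iota)\times\{\pm\}\times\mathbb S^2$. We may take the $a_i$ within $\lambda^{-C_4}$ of this support, and at mutual distances at least $\lambda^{-3C_4}$. We may also assume that $m_i'=(Q^\circ)^Tm^{(i)}$ is never parallel to $m_2$. Apply Proposition \ref{amp} to the triples $(a_i,\varsigma_i,m_i')$.

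At $(T,a_*,\varsigma_*)$ there is a direction orthogonal to both $n_2$ and $h$. By Lipschitz continuity, if $C_4$ is large, some triple satisfies the hypothesis of part (ii). Which triple does so depends on the path. We delete all triples that violate the deterministic condition $|\Omega\cdot m'|\ge\lambda^{-C}|m'|$ of (ii). This does not delete the good triple.

The new cells are $\bar B(a_i,K'^{-1/2})\times I'_{\varsigma_i}\times I'_+$, with normal $m^{(i)}$. In each cell the new $\chi$ is a product of rescaled bumps. For large $C_0$ the deterministic conditions of Definition \ref{stage} hold. In particular, moving $a$ by at most $C/k$ and then by at most $C/k^2$ adjusts the two phases in turn. This gives the density of $\iota(\T^3)$, and a label in each cell at which $\chi\circ\iota=1$.

Throughout a new cell, the matrix of the amplitude equation is within $K'^{-1/4}$ of the one given by \eqref{plateau} at $a_i$. Hence \eqref{cov}, Proposition \ref{amp}(i) and Lemma \ref{gev}(i) give (c), with $g=\hat g$.

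In the good cell, apply Lemma \ref{gev}(ii) and then Lemma \ref{gev}(i) with the weight $|w|$. The true propagator satisfies $|U(t,s_1)|\ge|w(t)|/2$. Since $\det U=1$, we also have $|U(s_1,0)^{-1}|=|U(s_1,0)|\le\hat P^3$. Therefore
\[
|U(t,0)|\ge\hat g(t)/(2\hat P^4)\qquad(0\le t\le T).
\]
For $t\le s_1$ this is just $|U|\ge1$.

It remains to choose $f$. Fix a frame in each cell, and rotate all of them about their normals by a common angle. At a given time and label, the angles for which $|U(t,0)f|<\lambda^{-2}|U(t,0)|$ have measure at most $C\lambda^{-2}$. There are fewer than $\lambda$ times at which $\log\hat g$ first reaches an integer. By Fubini's theorem, some deterministic angle gives $\hat g\le P_{n+1}\Psi$ outside an event of probability $C/\lambda$.

Finally $\hat g(T)=\lambda^{\sqrt{2r}/30}$. So \eqref{PsiPhi}, applied at stage $n+1$, gives $\Phi(T)\ge\Gamma_{n+1}$. This proves (d), and with it Proposition \ref{step}.

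\section{Technical results}\label{s4}

\subsection{Linear systems and Gevrey bounds}

\begin{lemma}\label{gev}
Let $U$ be the propagator of $\dot w=M(t,z)w$ on an interval of length at most $1$, and let $\Lambda\ge1$.

{\rm(i)} Suppose that $|U(t,s)|\le\Lambda g(t)/g(s)$ for all $z$. A change of $M$ by $\eta_0\le1/\Lambda$ changes $U$ by at most $3\Lambda^2\eta_0\,g(t)/g(s)$. If $\|M\|_\rho\le\Lambda$, then $\|U(t,s)\|_{\rho/\Lambda^2}\le3\Lambda g(t)/g(s)$.

{\rm(ii)} Let $M$ be traceless and $2\times2$, with $|M|\le\Lambda$. If a solution satisfies $0<|w(s)|\le\Lambda|w(t)|$ for $s\le t$, then $|U(t,s)|\le4\Lambda^3|w(t)|/|w(s)|$.

{\rm(iii)} On a torus of dimension at most $5$, suppose that $\sup|f|\le S$ and $\|f\|_\rho\le e^LS$, with $L\ge2$. Then $\|f\|_{(\rho/L)^C}\le(L/\rho)^CS$.
\end{lemma}

\begin{proof}
Part (i) follows from Duhamel's formula and Gr\"onwall's lemma for $U(t,s)g(s)/g(t)$. For the Gevrey bound, apply Duhamel's formula to each $\partial^\gamma U$ and sum. The differentiated terms of $M$ contribute at most $1/\Lambda$ at radius $\rho/\Lambda^2$.

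For (ii), $U$ is triangular in the orthonormal frame that follows $w$, with diagonal entries $(|w(t)|/|w(s)|)^{\pm1}$. The remaining entry is at most $2\Lambda\int_s^t|w(t)||w(s)||w(t')|^{-2}\dd t'$.

For (iii), the Fourier coefficients satisfy $|\hat f(q)|\le S\min\{1,C\exp(L-\sqrt{\rho|q|}/C)\}$, while $\|e^{2\pi iq\cdot z}\|_{\rho'}\le\exp(C\sqrt{\rho'|q|})$. Split the Fourier series at $|q|=C'L^2/\rho$.
\end{proof}

\subsection{The linearized equation and the correction step}

\begin{lemma}\label{base}
Let $Y$ be a map on $[0,T]\times\T^3$ with $|\det\nabla Y-1|\le\frac14$. Suppose that $\dot Y,\nabla Y,\nabla\dot Y$ have norm at most $K$ at radius $\rho_0$, where $K\ge2$ is arbitrary. There are constants $C$ and $C_2$, depending only on the noise, such that the following hold for $\rho\le\rho_0K^{-C}$.

{\rm(i)} For compatible $R$, the equation $D\cE(Y)Z=R$ has a solution with $Z(0)=0$ and $\nt Z_{\rho-\ell}\le(K/\ell)^C\nn R_\rho$, for the weight $\mu_0=\exp(K^{C_2}(t-T))$. Any larger $C_2$ also works.

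{\rm(ii)} If the residual of $Y$ has norm $\eta_0\le\rho^{2C}e^{-2K^C}$ at radius $\rho$, then there is an exact solution within $\rho^{-C}e^{K^C}\eta_0$ of $Y$ in the unweighted norm $\nt\cdot_{\rho/2}$.
\end{lemma}

\begin{proof}
Write $D\cE(Y)Z=\mathcal P\dot Z+\mathcal QZ$. Both operators are of first order in $a$ and take compatible values. Their coefficients depend only on $(t,Y,\dot Y,\nabla Y,\nabla\dot Y)$ and have norm at most $K^C$. The map $X$ is a local diffeomorphism of degree one, hence a diffeomorphism. If $\tilde V\circ X=\nabla\phi_t(Y)V$, then
\[
\mathcal PV=\Big(\det F\,(\operatorname{div}\tilde V)\circ X,\ \ \operatorname{adj}F\,(\operatorname{curl}\tilde V)\circ X,\ \ \int\tilde V\circ X\Big).
\]
So $\mathcal P$ maps onto the compatible triples, and $\|V\|_{H^1}\le K^C\|\mathcal PV\|_{L^2}$.

Apply this estimate to $\partial^\gamma V$ and sum with the Gevrey weights. The commutators contain only differentiated coefficients. These contribute at most $K^C\rho/\rho_0$, so the commutators are absorbed. Thus $\mathcal P^{-1}$ and $\mathcal P^{-1}\mathcal Q$ are bounded by $K^C$ on the Gevrey spaces built on $L^2$ and $H^1$, with no loss of radius. Gr\"onwall's lemma and Sobolev embedding give (i).

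For (ii), use Newton's iteration with radius losses $\ell_i=2^{-i-2}\rho$. The residuals obey $\eta_{i+1}\le e^{K^C}\ell_i^{-C}\eta_i^2$, so the iteration converges. The corrections are so small that the bounds on the coefficients and on their differentiated terms persist. These bounds are all that the proof of (i) uses.
\end{proof}

\begin{proof}[Proof of Proposition \ref{corr}]
Put $M_0=\nabla Y_0$ and $M_j=M_{j-1}+\partial_{\theta_j}y_j\otimes m_j$. The extended gradient of the map is
\[
M_2+k^{-1}(\nabla y_1+\partial_{\theta_1}y_2\otimes m_1)+k^{-2}\nabla y_2 ,
\]
where the base gradient $\nabla$ has coefficients at most $Ck_n^2\le\Lambda$. Let $\cE^\infty(y)$ be the expression obtained from $\cE$ by inserting $(Y_0,\dot Y_0,M_2,\dot M_2)$.

By \eqref{rank}, passing from $M_{j-1}$ to $M_j$ adds a term linear in $\partial_{\theta_j}y_j$, which therefore has zero $\theta_j$-mean. So $\cE^\infty$ is triangular. Its part of index $0$ is $\cE(Y_0)$, and its part of index $j$ is this added term.

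Expand $\phi_t$ in Taylor series about $Y_0^*$. After a radius loss $\ell$ we get
\[
\nn{(D\cE(y)-D\cE^\infty(y^*))Z}\le\Lambda^Ck^{-1/2}\nt Z,\qquad
\nn{\cE(y-Z)-\cE(y)+D\cE(y)Z}\le\Lambda^C\nt Z^2,
\]
the latter for $\nt Z\le k^{-1/2}$. To check the weights, note that each term contains a factor $Z$, and that an oscillating term contains an oscillating factor. If that factor comes from $Z$, it has weight $\mu_1$. Otherwise it has weight $\mu_1/\mu_0$, and $Z$ supplies $\mu_0$.

It thus suffices to solve $D\cE^\infty(y^*)Z=R$ with bound $\Lambda^C$ and relative error $\Lambda^C/k$. The part $R_0$ is compatible on the base, so (P2) provides $Z_0$.

For $j=1$ and then $j=2$, move the terms containing $Z_0,\dots,Z_{j-1}$ to the right side, and call the result $\tilde R$. These terms are linear in $y_j^*$, so they have the required weight, support and mean. Write $\partial_{\theta_j}Z_j=M_{j-1}w$. By \eqref{rank}, up to relative errors $\Lambda^C/k$ caused by the residual of the base, the equations are
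\[
\partial_t(m_j\cdot w)=\tilde R^1,\qquad m_j\times G\dot w-(\Omega^{(j-1)}\cdot m_j)w+(m_j\cdot w)\Omega^{(j-1)}=\tilde R^2,
\]
where $G$ is the Gram matrix of $\nabla\phi_t(Y_0^*)M_{j-1}$.

The first equation determines $m_j\cdot w$. The projection of the second onto $m_j^\perp$ is a forced version of the equation for $\alpha$ or, by \eqref{cov}, for $\beta$. We solve it with $w(0)=0$, using (P3). Both operations are pointwise in space and phase, with coefficients independent of $\theta_j$. They therefore preserve supports and zero $\theta_j$-means.

The second increment in \eqref{rank} is always orthogonal to $m_j$. So the only term left unsolved is $m_j\cdot R_j^2$. Compatibility expresses $k^j\partial_{\theta_j}(m_j\cdot R_j^2)$ through the slower derivatives of $R^2_j$. This term is therefore at most $\Lambda^Ck^{-1}\nn R$. Taking $C_3$ large completes the proof.
\end{proof}

\subsection{Estimates for the second wave}

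\begin{proof}[Proof of Lemma \ref{second}]
We absorb the sign $\varsigma$ into $\alpha$. Subscripts $1,2$ on $\alpha$ and $x$ denote components along $f,e$. Put $c_1=\Omega\cdot m_1$ and $c_2=\Omega\cdot m_2=c_1+O(\eps)$.

\smallskip\textbf{Step 1} ($\delta\gtrsim1$). Write $\beta=x-\eps x_2m$ with $x\in m^\perp$. On $m^\perp$ let $L=I-\eps\alpha\otimes e$. Then $\det L=\delta$, $L\alpha=\delta\alpha$ and $Q_1\dot\beta=L\dot x-\eps\dot x_2m$. If $\dot\alpha=M\alpha$ is the equation for $\alpha$, the equation for $\beta$ becomes
\[
\dot x=(\delta^{-1}L^{-1}ML+O(\eps))\,x,
\]
with a matrix of the stated rational form.

We have $\dot L=M(L-I)$ and $\operatorname{tr}M=0$, so $\dot\delta=\operatorname{tr}(ML)$. The Cayley--Hamilton theorem gives $LML=\dot\delta L+\delta M$ and $D:=\delta^{-1}L^2=(1+\delta^{-1})L-I$. Hence $\dot D+\delta^{-2}LML=MD$. It follows that $Dx$ solves a system with matrix $M+O(\eps)$. Now (c) and Lemma \ref{gev}(i) give (i). They also give $|Dx-\alpha|\lesssim\eps\sigma g_i$, that is,
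\begin{equation}\label{early}
|x-\alpha/\delta|\le\lambda^{o(1)}\qquad\text{while }\delta\ge\delta_0 .
\end{equation}

\smallskip\textbf{Step 2} (a scalar equation). Let $\tau_e=Ff\cdot Fe/|Ff|^2$ and $\tau_m=Ff\cdot Fm/|Ff|^2$. Let $v_0$ and $v$ be the components of $Fe$ and $F(\delta e-\eps m)$ orthogonal to $Ff$. Put $V=x_2=e\cdot\beta$ and
\[
b=FQ_1\dot\beta=(\dot x_1-\eps\alpha_1\dot V)Ff+\dot V\,F(\delta e-\eps m).
\]
Testing the amplitude equation against $f$ and $e-\eps m$ gives
\[
Ff\cdot b=c_2V,\qquad W:=v\cdot b=|v|^2\dot V=-c_2\big(x_1-\eps\alpha_1V+(\delta\tau_e-\eps\tau_m)V\big).
\]
Differentiate $W$, using the first identity and its analogue $\dot\alpha_1+\tau_e\dot\alpha_2=c_1\alpha_2/|Ff|^2$. With $W_0=|v_0|^2\dot\alpha_2$, we obtain the Stieltjes identities
\begin{equation}\label{SL}
\dd W=-c_2V(\delta\,\dd\gamma_e-\eps\,\dd\gamma_m),\qquad\dd W_0=-c_1\alpha_2\,\dd\gamma_e .
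\end{equation}
Here $\gamma_e=\tau_e+\int c_1|Ff|^{-2}\dd t$ and $\gamma_m=\tau_m-\int(\Omega\cdot e)|Ff|^{-2}\dd t$ are $O(1)$ in $C_t^{1/3}$.

Define $\hat\delta=v\cdot v_0/|v_0|^2$. Then $\hat\delta=\delta-\eps\varrho$, where $\varrho=O(1)$ in $C^{1/3}_t$, and $|v|^2=|v_0|^2(\hat\delta^2+O(\eps^2))$.

\smallskip\textbf{Step 3} ($\delta\le\delta_0$). By \eqref{trans}, this region is empty or an interval $[t_0,T]$, on which $-\dot\delta\asymp1$. Suppose that $|\varphi|+\delta|\dot\varphi|\le S+S'/\delta$ on $[s,t]\subset[t_0,T]$. For $\gamma=\gamma_e,\gamma_m$ we have $|\gamma(t)-\gamma(t')|\lesssim\delta(t')^{1/3}$ when $t'\le t$. Integration by parts gives
\begin{equation}\label{young}
\Big|\int_s^t\varphi\,\dd\gamma\Big|\lesssim S\delta_0^{1/3}+S'\delta(t)^{-2/3}.
\end{equation}
The implicit constant does not depend on $\delta_0$. We take $\delta_0$ small enough for the absorptions below.

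For an arbitrary solution, let $S=\delta(s)|V(s)|+\sup_{[s,t]}|W|$. Integrating $\dot V=W/|v|^2$ gives $\delta|V|+\delta^2|\dot V|\lesssim S$. By \eqref{SL} and \eqref{young}, $S\le2(\delta|V|+|W|)(s)$. The propagator is therefore at most $\lambda^C$ on $[t_0,T]$. Together with Step 1, this proves the first claim of (ii).

For $\beta$ itself, let $V'=V-\alpha_2/\delta$, $W'=W-W_0$ and $S=\delta_0|V'(t_0)|+\sup_{[t_0,t]}|W'|$. Then
\begin{gather*}
\dot V'=W'/|v|^2+O(\delta^{-3}),\\
\dd W'=-(c_2\delta V'+(c_2-c_1)\alpha_2)\,\dd\gamma_e+c_2\eps(V'+\alpha_2/\delta)\,\dd\gamma_m .
\end{gather*}
So $\delta|V'|+\delta^2|\dot V'|\lesssim S+1/\delta$. By \eqref{young} and \eqref{early}, $S\le\lambda^{o(1)}\delta(t)^{-2/3}\le\lambda^{0.47}$, because $\delta\gtrsim\lambda^{-7/10}$. This gives the second bound in \eqref{track}.

For the first bound, fix $t$ and put $\tilde\delta(t')=\delta(t')-\eps\varrho(t)$. Then $|\tilde\delta-\hat\delta|\lesssim\eps\delta^{1/3}$ on $[t_0,t]$, and $\partial_{t'}(\alpha_2/\tilde\delta)=(1-\eps\varrho(t))\dot\alpha_2/\tilde\delta^2$. Hence
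\[
|\partial_{t'}(V-\alpha_2/\tilde\delta)|\le\lambda^{o(1)}\delta^{-2}(\delta^{-2/3}+\eps\delta^{-2})\le\lambda^{0.47}\delta^{-2}.
\]
Integrating, we get $|\hat\delta V-\alpha_2|\lesssim\lambda^{0.47}$. The orthogonal vectors $Ff$ and $v/|v|$ span $n_2^\perp$. Their products with $\Pi b_1-\hat\delta b$ are $c_1\alpha_2-c_2\hat\delta V$ and $-\hat\delta W'/|v|$, and both are $O(\lambda^{0.47})$. This proves \eqref{track} for $\delta\le\delta_0$. For $\delta\ge\delta_0$ it follows in the same way from \eqref{early}.
\end{proof}

\subsection{Amplification in the presence of noise}
We prove Proposition \ref{amp}. In this subsection $\lesssim$, $\asymp$ and $O$ allow factors $k_n^C$. By \eqref{scales}, these dominate $\log\lambda$ and are dominated by any fixed positive power of $r$. We write $\cO(x;y)$ for an It\^o differential whose drift is $O(x)$ and whose diffusion vector is $O(y)$ in $\ell^2$. The notation $A,\Xi,S,\cA,H$ is that of Appendix \ref{app}.

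All processes below are adapted, since they are built from the solution of \eqref{SE} with the deterministic datum $\Omega_n$. We stop them when $\|u\|_{H^{10}}$ exceeds $k_n^C$ or $\delta$ reaches $\eps$. On the event under consideration this happens after $T$. Thus $A=O(1)$, and $\dd\Xi$ and $\dd H$ are $\cO(1;1)$. The time $T$ is not a stopping time, and we use it only in pathwise inequalities.

We use one bound for all martingales. Given at most $e^{k_n^2}$ continuous local martingales $\mathcal M$, outside an event of probability $e^{-k_n}$ they all satisfy
\begin{equation}\label{mart}
|\mathcal M_t-\mathcal M_s|\le k_n^2\big(\langle\mathcal M\rangle_t-\langle\mathcal M\rangle_s+e^{-k_n^2}\big)^{1/2}\le k_n^5\big(\langle\mathcal M\rangle_t-\langle\mathcal M\rangle_s\big)+\tfrac14
\end{equation}
for all $s\le t$ with $\langle\mathcal M\rangle_t\le e^{k_n^2}$. This follows from a time change to Brownian motion, Gaussian tails and a union bound over a grid. Our martingales are indexed by the triples, by the intervals of Step 3, and by starting times in a deterministic grid of mesh $\lambda^{-C}$. Their number and their brackets are at most a fixed power of $\lambda$, which is below $e^{k_n^2}$.

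\smallskip\textbf{Step 1} (the shear). Put $j=-\dot\delta/\delta$ and $\gamma=\sqrt{2r}\,j$. Directly from the definitions,
\[
|\zeta_2|\asymp\delta,\quad|\Pi\zeta_1|\lesssim\eps/\delta,\quad b_1\cdot\zeta_2=-\dot\delta,\quad N=h\otimes n_2+O(1/\delta),\quad\dd n_2=\cO(1+\eps\delta^{-2};1).
\]
Write $h=h_1+h_2$, with $h_1=(\zeta_1\cdot n_2)\Pi b_1$ and $h_2=|\zeta_2|b_2$. Let $\varkappa=\hat\delta/(r|\zeta_2|)\asymp1/r$. By \eqref{track},
\begin{equation}\label{shear}
\begin{gathered}
\Pi b_1=-\varkappa h_2+O(\lambda^{1/2}),\qquad h=(1-\varkappa\,\zeta_1\cdot n_2)h_2+O(\lambda^{1/2}),\\
|h|\lesssim r\lambda,\qquad|\dot\delta|\lesssim\eps|b_1|\lesssim\eps|h|/r+\lambda^{-1/2}.
\end{gathered}
\end{equation}
Since $\zeta_1\cdot b_2=r\eps\,e\cdot\dot\beta$, we also get
\begin{equation}\label{rates}
n_2\cdot Nn_2=j+O(\tfrac1{r\delta}),\quad\varkappa\,\zeta_1\cdot h_2=j+O(\tfrac1{r\delta}),\quad2(\zeta_2\cdot b_1)(\zeta_1\cdot b_2)=\gamma^2+O(\delta^{-2}).
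\end{equation}

Let $\mathcal Lx=-\Pi(A\,\dd t+\dd\Xi^T)\circ x-(n_2\cdot\dd\cA\,n_2)\circ x$. By \eqref{kelvin},
\begin{align*}
\Pi\circ\dd h_2&=\mathcal Lh_2-\big[(n_2\cdot Nn_2)h_2+(\zeta_1\cdot h_2)\Pi b_1\big]\dd t,\\
\Pi\circ\dd h_1&=\mathcal Lh_1+\cO(\delta^{-1}+\eps\delta^{-3};\delta^{-1}).
\end{align*}
In the second line, each error contains $b_1\cdot n_2$ or a product of $b_1$ and $\Pi\zeta_1$, multiplied by $\dd n_2$ or by $\cO(1;1)$. These coefficients and their diffusion vectors are $O(1/\delta)$.

The leading terms in the square bracket cancel, by \eqref{shear} and \eqref{rates}. Its two scalar coefficients are also $O(\eps(|h|+\lambda^{1/2})/\delta)$, which controls their products with the errors $O(\lambda^{1/2})$. Since $\lambda^{-1/2}\lesssim\delta^{2/3}$, we conclude that
\begin{equation}\label{dh}
\Pi\circ\dd h=\mathcal Lh+O(\tfrac1{r\delta})\,h\,\dd t+\cO(\mathfrak e;\delta^{-1}),\qquad\mathfrak e=|h|\delta^{-1/3}+\delta^{-1}+\eps\delta^{-3},
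\end{equation}
where the factor $O(\frac1{r\delta})$ is a scalar.

\smallskip\textbf{Step 2} (the test wave). Let $\zeta=\hat F^{-T}m'$ and
\[
q=\frac{\Pi\zeta}{|\Pi\zeta|},\quad q'=n_2\times q,\quad y=\frac{\zeta\cdot n_2}{|\Pi\zeta|},\quad\vartheta=\frac1{\langle y\rangle},\quad v=h\cdot q,\quad\Theta=\log\frac{|\zeta_2|}{|\Pi\zeta|},
\]
where $\langle y\rangle=(1+y^2)^{1/2}$. Thus $\mathbf n=\vartheta(yn_2+q)$. Both $\zeta$ and $\zeta_2$ solve $\dd\zeta=-\dd\hat\cA^T\circ\zeta$, with $\dd\hat\cA=\dd\cA+N\dd t$. Hence, in Stratonovich form,
\begin{gather*}
\Pi\,\dd q=-(q\cdot\dd\hat\cA\,q')q',\qquad\dd\Theta=q\cdot\dd\hat\cA\,q-n_2\cdot\dd\hat\cA\,n_2,\\
e^{\Theta}\dd(ye^{-\Theta})=-q\cdot\dd\hat\cA\,n_2-n_2\cdot\dd\hat\cA\,q .
\end{gather*}
The contribution of $N$ to $h\cdot\dd q$ is $-(b_1\cdot q)(\zeta_1\cdot h-v\,\zeta_1\cdot q)\dd t$. Using \eqref{shear}--\eqref{dh}, we obtain the It\^o equations
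\begin{equation}\label{vy}
\begin{aligned}
\dd v&=\mathfrak c\,v\,\dd t-2\sum_lq\cdot S_l(X)h\,\dd B^l+\cO(\mathfrak e;|v|+\delta^{-1}),\qquad\mathfrak c=j+O\big(\tfrac{1+\eps|v|}{r\delta}\big),\\
\dd\Theta&=-j\,\dd t+\cO\big(1+\tfrac{1+\eps|v|}{r\delta};1\big),\\
\dd(ye^{-\Theta})&=e^{-\Theta}\big(-v\,\dd t+\cO(1+\eps\delta^{-2};1)\big).
\end{aligned}
\end{equation}

Define the rate $\kappa>0$ by
\[
\kappa^6=\delta^{-6}+(\vartheta|h|)^4+(\vartheta v)^6 .
\]
From \eqref{dh} and \eqref{vy} we get $\dd\vartheta=\cO(\kappa\vartheta;\vartheta)$, $\dd(\vartheta h)=\cO(\kappa^{5/2};\kappa^2)$ and $\dd(\vartheta v)=\cO(\kappa^2;\kappa^{3/2})$. Therefore $\dd\kappa=\cO(\kappa^2;\kappa^{3/2})$.

We apply the Jacobi system \eqref{jac} to $\hat F$, in the frame $E=(\vartheta(n_2-yq),q')$. In this frame $E^Tn_2=\vartheta e_1$. The vector $q'$ is the direction of the material vector $\zeta_2\times\zeta$, and $Nq'=O(1/\delta)$. So $\dd E^T\circ E=\cO(1/\delta;1)$. Also $|\mathbf a|\lesssim\kappa$, since $h\cdot\mathbf n=\vartheta v$. By \eqref{hess} and \eqref{rates},
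\[
-\dd\hat H=n_2\otimes n_2\circ\big(\gamma^2\dd t+2n_2\cdot(A\,\dd t+\dd S)\circ h\big)+\cO(\delta^{-2};\delta^{-1}).
\]
Here we replaced the direction of $\zeta_1$ by $n_2$, at a cost $\lambda\cdot\eps/\delta$. In It\^o form the Jacobi system becomes
\begin{equation}\label{xp}
\begin{aligned}
\dd\mathbf x&=\mathbf p\,\dd t+\cO(\kappa|\mathbf x|;|\mathbf x|),\\
\dd\mathbf p&=\gamma^2\vartheta^2\,\mathbf x_1e_1\,\dd t+\cO(\kappa|\mathbf p|+\kappa^2|\mathbf x|;\ |\mathbf p|+\kappa^{3/2}|\mathbf x|).
\end{aligned}
\end{equation}

\smallskip\textbf{Step 3} (the noise prevents lasting alignment). We claim that
\begin{equation}\label{occ}
\int_0^T\kappa\,\dd t\lesssim1
\end{equation}
for all triples, outside a further event of probability $e^{-k_n}$. This is the only place where (H2) is used.

Let $J=k_n^{C''}$, where $C''$ is large compared with the implicit exponents in this step. Partition time by the stopping times $\tau_0=0$ and $\tau_{i+1}=\tau_i+\ell$, where $\ell=\delta(\tau_i)/J$. On each interval $\delta$ changes by at most a factor $2$. Since $\int_0^T\dd t/\delta\lesssim1$, the number of intervals is $O(J)$. It therefore suffices to treat one interval.

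Let $\mathfrak h=\max\{|h(\tau_i)|,\ell^{-3/2}\}$. By \eqref{mart} and Steps 1--2, the quantities $h/\mathfrak h$, $q$, $\Theta$ and $X$ vary by $O(J^{-1/3})$ on the interval. Put
\[
\bar v=e^{\Theta(\tau_i)-\Theta}\,v/\mathfrak h,\qquad x(t)=y(\tau_i)-\mathfrak h\int_{\tau_i}^t\bar v\,\dd t' .
\]
By \eqref{vy}, $|ye^{\Theta(\tau_i)-\Theta}-x|\le1$ and $\dd\bar v=\cO(|\bar v|/\delta+\delta^{-1/2};1)$. Hence
\[
\kappa\lesssim\delta^{-1}+(\mathfrak h/\langle x\rangle)^{2/3}+|\dot x|/\langle x\rangle .
\]

Let $\tau$ be the first time in the interval at which $|\bar v|\le\ell^{1/2}$. Before $\tau$, the function $x$ is monotone with $|\dot x|\ge\mathfrak h\ell^{1/2}$. There the last two terms integrate to at most $C$ and $C\log\lambda$. After $\tau$, \eqref{mart} gives $|\bar v|\lesssim\ell^{1/2}$. The drift of $\bar v$ is then $O(\delta^{-1/2})$, hence at most $\ell^{-1/2}$, and
\[
|\bar v(t)-\bar v(s)|\lesssim(|t-s|+\mathfrak h^{-2/3})^{1/2}.
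\]

We first show that, after $\tau$, the integral of $|\dot x|/\langle x\rangle$ is controlled by that of $(\mathfrak h/\langle x\rangle)^{2/3}$. Measure time in units of $\mathfrak h^{-2/3}$, and consider a maximal subinterval on which $\bar v\ne0$. It contributes at most $C\log\lambda$ to the first integral, which settles the case in which $\bar v$ never vanishes. Otherwise $\bar v$ vanishes at an endpoint, so $|\dot x|\lesssim(1+l)^{1/2}$, where $l$ is the length of the subinterval. If $l\le1$ or $\min\langle x\rangle\ge l^{3/2}$, then $|\dot x|/\langle x\rangle\lesssim\langle x\rangle^{-2/3}$ pointwise. In the remaining case $\langle x\rangle\lesssim l^{3/2}$ throughout, so the subinterval contributes $\gtrsim1$ to $\int\langle x\rangle^{-2/3}$. This proves the control.

It remains to bound $\mathcal I=\int_\tau^{\tau_{i+1}}(\mathfrak h/\langle x\rangle)^{2/3}\dd t$. If $\mathfrak h=\ell^{-3/2}$, then $\mathcal I\le1$. Otherwise $q$ and $h/\mathfrak h$ are almost constant and, after $\tau$, almost orthonormal. By (H2) and \eqref{vy},
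\[
\tfrac34\sigma_0^2\le\dd\langle\bar v\rangle/\dd t\le\sigma_0^2
\]
for an $\mathcal F_\tau$-measurable $\sigma_0\in[1/C,C]$. After the first time at which this bound or the drift bound fails, continue $\bar v$ as $\sigma_0$ times a Brownian motion. On our event this changes nothing before $T$.

The drift has square integral at most $1$. Girsanov's theorem therefore gives a measure $\mathbb Q$, with $\mathbb P\le C\mathbb Q^{1/2}$ on events, under which $\bar v$ is a martingale on $[\tau,\tau_{i+1}]$. For fixed $t$ and $b>0$, put
\[
\mathcal M_s=x(s)-\mathfrak h(t-s)\bar v(s),\qquad R_s=b^2+\mathfrak h^2\sigma_0^2(t-s)^3/3\qquad(s\le t).
\]
Then $\mathcal M$ is a $\mathbb Q$-martingale with $\mathcal M_t=x(t)$, and $\dd\langle\mathcal M\rangle=-\theta\,\dd R$ with $\theta\in[\frac34,1]$.

We use a Gaussian barrier familiar from the $G$-heat equation (cf.\ \cite{HWZ}). The process $R^{-3/8}\exp(-\mathcal M^2/2R)$ is a supermartingale, because its drift is a nonnegative multiple of
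\[
\frac{3-4\theta}{8R}-\frac{(1-\theta)\mathcal M^2}{2R^2}\le0 .
\]
Thus $\mathbb Q(|x(t)|\le b\mid\mathcal F_s)\le C\big(b\,\mathfrak h^{-1}(t-s)^{-3/2}\big)^{3/4}$. Since $\frac34>\frac23$, it follows that
\[
\mathbb E_{\mathbb Q}\big[(\mathfrak h/\langle x(t)\rangle)^{2/3}\mid\mathcal F_s\big]\le\min\{\mathfrak h^{2/3},C/(t-s)\}.
\]
So at every time, the conditional expectation of the remaining part of $\mathcal I$ is at most $C\log\lambda$. Khasminskii's lemma \cite{Kh} then gives $\mathbb E_{\mathbb Q}\exp(\mathcal I/(2C\log\lambda))\le2$. Hence $\mathbb P(\mathcal I>k_n^5)\le e^{-k_n^3}$. A union bound over the intervals and triples proves \eqref{occ}.

\smallskip\textbf{Step 4} (upper bound). While $\delta\ge\lambda^{-2/3}$, \eqref{shear} gives $|\gamma|\lesssim|h|^{2/3}+1/\delta$, and so $|\gamma|\vartheta\lesssim\kappa$. By \eqref{xp}, the vector $\mathbf z=(\kappa\mathbf x,\mathbf p)$ satisfies $\dd\log|\mathbf z|=\cO(\kappa;\kappa^{1/2})$.

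Afterwards $\gamma>0$ and $\dd\gamma=\cO(\gamma/\delta;\gamma)$, by \eqref{trans}. With $\mathbf z=((\gamma+\kappa)\mathbf x,\mathbf p)$ we then get
\[
\dd\log|\mathbf z|\le\gamma\,\dd t+\cO(\kappa;\kappa^{1/2}).
\]
Apply \eqref{mart} to the solutions that start from a basis at each grid time. The changes of variables cost $\lambda^C$, and $U$ is bounded between consecutive grid times. Therefore $|U(t,s)|\le\lambda^Cg'(t)/g'(s)$, where
\[
g'(t)=\max\{1,\lambda^{-2/3}/\delta(t)\}^{\sqrt{2r}}\exp\Big(k_n^C\int_0^t\kappa\Big).
\]
By \eqref{delta}, $1/\delta(t)\lesssim1/(t_*-t)$ and $\delta(s)/\delta(t)\lesssim(t_*-s)/(t_*-t)$. With \eqref{occ}, this gives $g'(t)/g'(s)\le k_n^{C\sqrt r}e^{k_n^C}\hat g(t)/\hat g(s)$. Part (i) now follows from \eqref{scales}.

\smallskip\textbf{Step 5} (lower bound). Assume the hypothesis of (ii). Then $\delta\asymp t_*-t$ on $[0,T]$, and $|v(T)|+|y(T)|\le2\eps^2$. Let $s_0$ be the first grid time after $t_*-r^{-2}\lambda^{-2/3}$. We work on $[s_0,T]$.

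There $\mathfrak e\lesssim r\lambda\delta^{-1/3}$, and $\mathfrak c\ge0$ as long as $|v|\le\lambda$. So the term $\mathfrak cv$ only decreases $|v|$ as we go backward from $T$. By \eqref{vy}, \eqref{mart} and continuity,
\[
|v|\lesssim r\lambda\delta^{1/2},
\]
which is indeed below $\lambda$. Consequently $e^{\Theta-\Theta(s_0)}\asymp\delta/\delta(s_0)$. The last equation in \eqref{vy} then gives
\[
|y(t)|\lesssim\delta(t)\Big(\delta(T)^{-1/2}+\int_t^T\frac{|v|+1+\eps\delta^{-2}}\delta\,\dd t'\Big)\lesssim r\lambda\delta^{3/2}+\lambda^{2/5}\delta\lesssim r^{-2}.
\]
Also $\kappa\lesssim1/\delta$. Thus $\mathbf z=(\gamma\mathbf x,\mathbf p)$ satisfies
\[
\dd\mathbf z=\gamma\,(\mathbf p,\ \gamma\mathbf x_1e_1)\,\dd t+\cO(|\mathbf z|/\delta;\ |\mathbf z|\delta^{-1/2}).
\]

Let $z_+=(\gamma\mathbf x_1+\mathbf p_1)/\sqrt2$ and $\varrho=|\mathbf z|^2/z_+^2-1$. Start at $s_0$ with $z_+=1$ and $\varrho=0$. While $\varrho\le1$,
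\[
\dd\varrho\le-\gamma\varrho\,\dd t+\cO(\delta^{-1};\delta^{-1/2}),\qquad\dd\log z_+=\gamma\,\dd t+\cO(\delta^{-1};\delta^{-1/2}).
\]
Since $\gamma\gtrsim\sqrt r/\delta$, the bound \eqref{mart} shows that $\varrho$ cannot pass from $\frac12$ to $1$. It also shows that, for $s_0\le s\le t\le T$,
\[
z_+(s)\le2z_+(t),\qquad z_+(t)\ge e^{-k_n^C}\big(\delta(s_0)/\delta(t)\big)^{\sqrt{2r}}\ge\hat g(t)/\hat P^{1/2}.
\]

Normalize $|m'|=1$, and let $(\bar w,\varpi)$ be the corresponding solution of \eqref{gen}. Then $|\bar w|+|\varpi|$ is comparable to $z_+$ up to $\lambda^C$, and $|\dot{\bar w}|\le\lambda^C|\varpi|$. If $|\Omega\cdot m'|$ were below a large negative power of $\lambda$, then $\varpi$ and $\bar w$ would stay below $\lambda^C$. This contradicts the size of $z_+(T)$. So $|\Omega\cdot m'|\ge\lambda^{-C}$.

The difference $\bar w-\varpi/(\Omega\cdot m')$ is constant. Hence $|\varpi|$ itself is comparable to $z_+$, up to $\lambda^C$, from the first time $s_1$ at which $z_+$ reaches a suitable fixed power of $\lambda$. The function $w=\varpi/|\varpi(s_1)|$ solves the amplitude equation and has the properties stated in (ii). \qed

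\appendix
\section{Plane waves for the stochastic Euler equations}\label{app}

\paragraph{\bf Rank-one increments.}
The first two components of $\cE$ are pointwise functions of $(t,Y,\dot Y,M,\dot M)$, where $M=\nabla Y$. Keep $Y$ and $\dot Y$ fixed, and replace $M$ by $MQ$, with $Q=I+w(t)\otimes m$. Then the two components increase by
\begin{equation}\label{rank}
\partial_t(\det M\ m\cdot w)\qquad\text{and}\qquad m\times G\dot w-(\cE^2\cdot m)w+(m\cdot w)\cE^2 .
\end{equation}
Here $G=M^T\mathsf gM$ and $\mathsf g=\nabla\phi_t(Y)^T\nabla\phi_t(Y)$. The first formula follows from $\det Q=1+m\cdot w$. For the second, note that
\[
\cE^2\cdot(x\times x')=\nabla p\,x\cdot Mx'-\nabla p\,x'\cdot Mx,
\]
and that $\nabla p$ becomes $\nabla p\,Q+\mathsf gM\dot w\otimes m$. So $\cE^2$ becomes $(\operatorname{adj}Q)\cE^2+m\times G\dot w$.

\medskip\paragraph{\bf The velocity gradient along a trajectory.}
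In the rest of this appendix all differentials are Stratonovich. Put $A=\nabla u(X)$, $\dd\Xi=\sum_l\nabla\xi_l(X)\circ\dd B^l$ and $\dd\cA=A\,\dd t+\dd\Xi$. Let $\dd S$ be the symmetric part of $\dd\Xi$.

The velocity form of \eqref{SE} says that $\dd(u\circ X)+\dd\Xi^T(u\circ X)$ is a pressure gradient plus a spatial constant \cite{Holm,CFH}. Differentiating in the label gives
\begin{equation}\label{bg}
\dd F=\dd\cA\,F,\qquad(A-A^T)x=F\Omega\times x,\qquad\dd A=-A\,\dd\cA-\dd\Xi^TA-\dd H .
\end{equation}
Here $\dd H$ is the Hessian of the stochastic pressure plus $\sum_{l,i}u_i\nabla^2\xi_l^i\circ\dd B^l$, evaluated at $X$. By the elliptic equation for the pressure, the It\^o coefficients of $H$ are bounded by $C(1+\|u\|_{H^{10}})^2$.

\medskip\paragraph{\bf Waves.}
Assume \eqref{bg}, and let $\bar w,\varpi\perp m$ solve
\begin{equation}\label{gen}
m\times G\dot{\bar w}=\varpi,\qquad\dot\varpi=(\Omega\cdot m)\dot{\bar w}.
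\end{equation}
Then $\varpi$ solves \eqref{A}. Conversely, a solution $w$ of \eqref{A} gives $(\bar w,\varpi)=(w,(\Omega\cdot m)w)$.

Put $\zeta=F^{-T}m$ and $b=F\dot{\bar w}$. By \eqref{gen}, $\dd(F^Tb)=\dot{\bar w}\times\Omega\,\dd t+m\,\dd\pi$ for a scalar $\pi$. With \eqref{bg} and $\zeta\cdot b=0$, this gives the stochastic form of the equations of \cite{CC}:
\begin{equation}\label{kelvin}
\dd\zeta=-\dd\cA^T\zeta,\qquad\dd b=-(A\,\dd t+\dd\Xi^T)b+\zeta\,\dd\pi,\qquad|\zeta|^2\dd\pi=2\zeta\cdot(A\,\dd t+\dd S)b .
\end{equation}
If $\bar w=w$ solves \eqref{A}, then $\zeta\times b=(\Omega\cdot m)Fw$. Substitution shows that \eqref{bg} holds again, with the same $\Omega$ and $\Xi$, for
\begin{equation}\label{hess}
F(I+w\otimes m),\qquad A+b\otimes\zeta,\qquad\dd H-\zeta\otimes\zeta\,\dd\pi .
\end{equation}
Applying this twice gives \eqref{bg} for $\hat F$, $A+N$ and a differential $\dd\hat H$.

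\medskip\paragraph{\bf The Jacobi system.}
For a solution of \eqref{gen}, let $\mathcal J=F\bar w$ and $p=b+A\mathcal J$. By \eqref{bg} and \eqref{kelvin},
\[
\dd\mathcal J=p\,\dd t+\dd\Xi\,\mathcal J,\qquad\dd p=-\dd\Xi^Tp-\dd H\,\mathcal J+\zeta\,\dd\pi .
\]
Let $\mathbf n=\zeta/|\zeta|$, and let the columns of $E$ be an orthonormal frame of $\mathbf n^\perp$. Put $\mathbf x=E^T\mathcal J$, $\mathbf p=E^Tp$ and $\mathbf a=E^TA^T\mathbf n$. Then $p\cdot\mathbf n=\mathbf a\cdot\mathbf x$ and $\dd E^T\mathbf n=\mathbf a\,\dd t+E^T\dd\Xi^T\mathbf n$. The noise terms containing $p\cdot\mathbf n$ cancel, and we are left with
\begin{equation}\label{jac}
\begin{aligned}
\dd\mathbf x&=\mathbf p\,\dd t+(\dd E^TE+E^T\dd\Xi\,E)\mathbf x,\\
\dd\mathbf p&=(\dd E^TE-E^T\dd\Xi^TE)\mathbf p+(\mathbf a\otimes\mathbf a\,\dd t-E^T\dd H\,E)\mathbf x .
\end{aligned}
\end{equation}
For $|m|=1$, the map $(\bar w,\varpi)\mapsto(\mathbf x,\mathbf p)$ and its inverse are bounded by polynomials in $|F^{\pm1}|$ and $|A|$.

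\end{document}
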